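\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bs}{\backslash}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Nm}{\operatorname{N}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Sublinear homology bounds for lattices in orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

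\begin{abstract}
We prove that the Betti numbers over any field and the logarithm of the torsion in the homology of lattices in $\SO^\circ(p,q)$ are sublinear in the covolume, in every degree below the real rank $q$, provided that $p+q$ is odd and $p\geq 7q-1$. The lattices may be uniform, have torsion and be pairwise non-commensurable. This settles a conjecture of Li, L\"oh, Moraschini, Sauer and Uschold for infinitely many simple Lie groups of each rank $q\geq2$.

For the other signatures with $p+q$ odd, we obtain the same conclusion in a range of degrees that is linear in the rank.
\end{abstract}
\maketitle

\section{Introduction}

The homology of a locally symmetric space can only be large if its volume is large. For the Betti numbers, this goes back to Gromov \cite{BGS}. Bounds for the torsion come from \emph{efficient simplicial models}: one covers the space, or its thick part, by few sets, passes to the nerve and counts simplices. The outcome is an estimate
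\[
\log|\tors H_j(M;\Z)|\leq C\cdot\Vol(M).
\]
Such models were built by Gelander \cite{Gelander} for non-compact arithmetic manifolds, by Bader, Gelander and Sauer \cite{BaGS} in negative curvature, and by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} for compact arithmetic manifolds. Senska \cite{Senska} treated hyperbolic orbifolds. He adapted the cover to the singular submanifolds and stretched some of its balls along geodesics.

In higher rank, a linear bound is expected to be far from the truth in low degrees. Let $G$ be a semisimple Lie group of real rank at least $2$, with finite center and without compact factors. Write $\Vol(\Gamma)$ for the covolume of a lattice. Li, L\"oh, Moraschini, Sauer and Uschold \cite[Conjecture 1.15]{LLMSU} conjecture that every sequence of irreducible lattices $\Gamma_i<G$ with $\Vol(\Gamma_i)\to\infty$ satisfies
\begin{equation}\label{conj}
\frac{\dim_{\K}H_j(\Gamma_i;\K)}{\Vol(\Gamma_i)}\to0
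\qquad\text{and}\qquad
\frac{\log|\tors H_j(\Gamma_i;\Z)|}{\Vol(\Gamma_i)}\to0
\end{equation}
for all finite prime fields $\K$ and all $j<\operatorname{rank}_\R G$.

Much is known in degree one. Abert, Gelander and Nikolov \cite{AGN} treated subgroups of right-angled lattices, and Fr\k{a}czyk \cite{Fr} the field with two elements. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} obtained the first limit for torsion-free Benjamini--Schramm convergent sequences. Slutsky \cite{Slutsky} proved the second limit for such sequences and extended the first to lattices with torsion.

In higher degrees, Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved \eqref{conj} for Farber sequences in one fixed arithmetic lattice, in degrees below its $\Q$-rank. They ask whether arbitrary sequences of lattices can be handled. To our knowledge, the conjecture has not been established for any group $G$ of rank at least $3$.

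We prove it for a family of orthogonal groups. Let $p>q\geq2$ with $p+q$ odd, let $G=\SO^\circ(p,q)$ be the identity component, and put
\[
r:=\min\Big(q,\Big\lfloor\frac{p+q+1}{8}\Big\rfloor\Big).
\]
Thus $r$ equals the real rank $q$ as soon as $p\geq7q-1$. Our main result is the following.

\begin{thmA}[see Theorem \ref{thm:main}]
Every sequence of lattices $\Gamma_i<G$ with $\Vol(\Gamma_i)\to\infty$ satisfies \eqref{conj} for all $j<r$, uniformly in the field $\K$. In particular, the conjecture holds for $\SO^\circ(p,q)$ if $p+q$ is odd and $p\geq7q-1$.
\end{thmA}

Each lattice in $G$ is defined over a totally real number field, with discriminant $D$, and we will attach to it an ideal $\nn$, its level. When one of these is large, we get an explicit saving.

\begin{thmA}[see Theorem \ref{thm:explicit}]
Assume $r\geq2$. There is a constant $C=C(p,q)$ such that
\[
\dim_\K H_j(\Gamma;\K)+\log|\tors H_j(\Gamma;\Z)|\leq C\cdot\frac{\Vol(\Gamma)}{(D\cdot\Nm\nn)^{1/20}}
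\]
for all lattices $\Gamma<G$, all fields $\K$ and all $j<r$.
\end{thmA}

The idea is to build the efficient models on suborbifolds instead of on the whole orbifold. We single out a family of totally geodesic suborbifolds, the orthogonal complements of certain integral frames. Siegel's mass formula shows that their total volume is a small fraction of $\Vol(\Gamma)$. Their incidence complex is highly acyclic, so they account for the homology in degrees below $r$. A linear bound for each of them then gives a sublinear bound for $\Gamma$.

This leaves the subgroups of finitely many lattices. For these we use a cover built from F\o lner sets, which loosely resemble the stretched balls of \cite{Senska} but serve a different end: we stretch every ball, in such a way that the nerve has few simplices.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:frames} constructs the frames, estimates their density and proves the acyclicity of their complex. The two simplicial models are built in Section \ref{sec:model}. In Section \ref{sec:appl} we deduce the homology bounds.

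\subsection{Attribution}

The use of nerves in Section \ref{sec:model} to bound homology follows \cite{Senska}, which builds on \cite{Gelander,BaGS}. Complexes of frames and their spectral sequences come from homological stability; see Vogtmann \cite{Vogtmann} and Charney \cite{Charney}. Using an action on a Tits building whose stabilizers have infinite amenable normal subgroups is the idea of \cite{ABFG}. Parabolic subgroups opposite to their Galois conjugates are familiar from Phan theory. Our random choice of centers is Broder's min-wise hashing \cite{Broder}; other random covers are used in \cite{FMW,Slutsky}.

\section{Preliminaries}\label{sec:prelim}

We keep $p$, $q$, $r$ and $G$ as above and put $n:=p+q$. For $r\leq1$ the main theorem concerns at most $H_0$, so we assume $r\geq2$. Then
\[
n\geq8r-1\geq15\qquad\text{and}\qquad p\geq4r.
\]
For $0\leq s\leq r$, let $G_s:=\SO^\circ(p-s,q)$, with symmetric space $X_s$ and a fixed Haar measure. The letters $C$ and $c$ denote positive constants that depend only on these data and may change from line to line. Chains are measured in the $\ell^1$-norm.

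\begin{lem}[Gabber; see \cite{Soule}]\label{lem:gabber}
Consider a chain complex of based free abelian groups with $N$ basis elements in degree $j$. If the boundary of each basis element of degree $j+1$ has norm at most $\beta$, where $\beta\geq1$, then $|\tors H_j|\leq\beta^N$.
\end{lem}

Indeed, $\tors H_j$ embeds in the torsion of the cokernel of $\partial_{j+1}$. The order of the latter divides every non-zero minor of maximal size, and Hadamard's inequality applies.

Let $k$ be a totally real number field, with degree $d$, discriminant $D$ and ring of integers $\OO$. We will use Minkowski's bound $D\geq(d^d/d!)^2\geq e^{2d-2}/d$. As $e^{1.96}>7$, it implies
\begin{equation}\label{mink}
d\leq C\log(2D)\qquad\text{and}\qquad 7^d\leq C D^{49/50}.
\end{equation}

Let $(V,Q)$ be a quadratic space over $k$ that has signature $(p-s,q)$ at one real place $v_0$ and is positive definite at the others. We write $\langle x,y\rangle:=Q(x+y)-Q(x)-Q(y)$. A lattice in $G_s$ is \textbf{defined over $k$} if, for some such $V$ and some isometry $V_{v_0}\cong\R^{p-s,q}$, it is an arithmetic subgroup of $\SO(V)(k)$.

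Since $n$ is odd, the adjoint groups of the type of $G$ are the groups $\SO(V)$. Hence, by Margulis' arithmeticity theorem \cite{Margulis}, every lattice in $G$ is defined over some $k$. All these groups are of type $F_\infty$ \cite{BorelSerre}. We also need the following consequence of the Stuck--Zimmer theorem.

\begin{thm}[\cite{7s}; see also \cite{AGN}]\label{thm:farber}
Let $\Gamma<G$ be a lattice, let $\Gamma_i$ be pairwise distinct subgroups of finite index, and let $1\neq\gamma\in\Gamma$. Then the proportion of points of $\Gamma_i\bs\Gamma$ fixed by $\gamma$ tends to $0$.
\end{thm}

Characteristic classes give the homology of a lattice a free part, which is inconvenient when estimating torsion. We remove it by passing to a bundle. The space $\widehat X_s:=G_s/\SO(p-s)$ is a principal $\SO(q)$-bundle over $X_s$. For a lattice $\Gamma<G_s$, put
\[
Y(\Gamma):=E\Gamma\times_\Gamma\widehat X_s .
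\]

\begin{lem}\label{lem:finite}
If $\Gamma<G_s$ is defined over $k$, then $H_b(Y(\Gamma);\Z)$ is finite for $1\leq b<r$.
\end{lem}

\begin{proof}
These groups are finitely generated, so it suffices to treat real cohomology. By transfer we may assume that $\Gamma$ is torsion-free.

The map from the $G_s$-invariant forms on $X_s$ to $H^j(\Gamma;\R)$ is bijective for $j<r$ and injective for $j=r$. For uniform $\Gamma$, this is Matsushima's formula together with the vanishing theorem below the real rank \cite[Chapters V, VII]{BW}; the real rank of $G_s$ is at least $r$.

For non-uniform $\Gamma$ we have $k=\Q$. Let $\rho$ be half the sum of the positive $\Q$-roots, counted with multiplicity. Borel \cite[7.5]{Borel1}, \cite[4.4]{Borel2} proves that the map is injective for $j\leq j_0$, and bijective if $j$ is also below the real rank. His hypothesis is that $\rho-\mu$ has positive coefficient on every simple root, for all sums $\mu$ of at most $j_0$ positive roots. Here each simple root has coefficient at least $(n-s-2)/2>2r$ in $\rho$, and at most $2$ in any root. So $j_0=r$ is allowed.

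Now compare the spectral sequences of $\widehat X_s\to X_s$ for $G_s$-invariant and for $\Gamma$-invariant forms. It follows that in degrees below $r$, the cohomology of $\Gamma\bs\widehat X_s\simeq Y(\Gamma)$ is that of the $G_s$-invariant forms on $\widehat X_s$. The latter is the cohomology of the compact dual $\SO(n-s)/\SO(p-s)$, which is $(p-s-1)$-connected, and $p-s\geq r$.
\end{proof}

We can therefore define
\[
\tau(\Gamma):=1+\sum_{b=1}^{r-1}\log|H_b(Y(\Gamma);\Z)|.
\]

\begin{lem}\label{lem:tau}
For every lattice $\Gamma<G$, every field $\K$ and every $j<r$,
\[
\dim_\K H_j(\Gamma;\K)+\log|\tors H_j(\Gamma;\Z)|\leq C\tau(\Gamma).
\]
\end{lem}

\begin{proof}
The space $Y(\Gamma)$ is the homotopy fiber of a map $B\Gamma\to B\!\SO(q)$. The base is simply connected and has finitely many cells in each dimension. By the Serre spectral sequence, $H_j(\Gamma;\Z)$ has a finite subgroup of order at most $e^{C\tau(\Gamma)}$ whose quotient embeds in $H_j(B\!\SO(q);\Z)$. This bounds both the torsion and the number of generators. The universal coefficient theorem finishes the proof.
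\end{proof}

\section{Arithmetic frames}\label{sec:frames}

In this section $\Gamma<G$ is a lattice, defined over $k$ by the space $V$. For a prime $\pp$ of $k$, we write $\varpi$ for a uniformizer and $\ell:=\Nm\pp$. A hyperbolic plane over $\OO_\pp$ is a free module of rank two with the form $xy$.

\subsection{Choosing an invariant lattice}

\begin{lem}\label{lem:lattice}
There are a $\Gamma$-invariant $\OO$-lattice $\Lambda\subset V$, a fractional ideal $\fa\supseteq Q(\Lambda)$ and an ideal $\nn=\prod\pp^{\nu_\pp}$ with $0\leq\nu_\pp\leq(n-1)/2$, such that the following holds for each $\pp$. Let $\alpha_\pp$ generate $\fa_\pp$, equip $\Lambda_\pp$ with the form $Q_\pp:=Q/\alpha_\pp$, and let $\Lambda_\pp^\#$ be the dual lattice.
\begin{enumerate}
\item $\Lambda_\pp$ contains an orthogonal sum of $e_\pp\geq(n-\nu_\pp)/2-1$ hyperbolic planes. In particular $e_\pp\geq2r-1$.
\item $[\Lambda_\pp^\#:\Lambda_\pp]\geq\ell^{\nu_\pp}$ and $2\varpi\Lambda_\pp^\#\subseteq\Lambda_\pp$. If $\pp\nmid2\nn$, then $\Lambda_\pp^\#=\Lambda_\pp$.
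\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gamma$ preserves some $\OO$-lattice. It is integral and self-dual at almost all primes, and at those we keep it. Fix one of the other primes. For an $\OO_\pp$-lattice $\Lambda'$ on which a form $Q'$ is integral, put
\[
R(\Lambda',Q'):=\{y\in\Lambda':\langle y,\Lambda'\rangle'\subseteq\pp,\ Q'(y)\in\pp\}.
\]
This is a sublattice containing $\varpi\Lambda'$.

Let $\Lambda_1$ be maximal among the $\Gamma$-invariant $\OO_\pp$-lattices on which $Q$ is integral. Put $\Lambda_2:=R(\Lambda_1,Q)$ and $\Lambda_3:=R(\Lambda_2,Q/\varpi)$. Then $\varpi^{-1}\Lambda_3$ is invariant, integral and contains $\Lambda_1$, so $\Lambda_3=\varpi\Lambda_1$. Thus the dimensions of $\Lambda_1/\Lambda_2$ and $\Lambda_2/\Lambda_3$ add up to $n$. Let $(\Lambda_\pp,\alpha_\pp)$ be $(\Lambda_1,1)$ if the first is the larger one, and $(\Lambda_2,\varpi)$ otherwise. Put $R:=R(\Lambda_\pp,Q_\pp)$ and $\nu_\pp:=\dim R/\varpi\Lambda_\pp$. In both cases $\nu_\pp\leq(n-1)/2$ and $R(R,Q_\pp/\varpi)=\varpi\Lambda_\pp$.

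The form induced on $\Lambda_\pp/R$ has no non-zero isotropic vector in its radical. Over a finite field, every form in three variables is isotropic. So we can split off hyperbolic planes until at most two dimensions remain, and they lift by Hensel's lemma. This proves (1).

The index bound in (2) holds because $\varpi^{-1}R\subseteq\Lambda_\pp^\#$. If $2\varpi\Lambda_\pp^\#\not\subseteq\Lambda_\pp$, there is $y\in\Lambda_\pp\setminus\varpi\Lambda_\pp$ with $\langle y,\Lambda_\pp\rangle/\alpha_\pp\subseteq2\pp^2$. Then $Q_\pp(y)\in\pp^2$, so $y\in R(R,Q_\pp/\varpi)=\varpi\Lambda_\pp$, a contradiction. Finally, for odd $\pp$ the radical of the bilinear form modulo $\pp$ is $R/\varpi\Lambda_\pp$, which gives the last claim.
\end{proof}

We fix such data for each $\Gamma$ and call $\nn$ the \textbf{level} of $\Gamma$.

\begin{lem}\label{lem:finitelymany}
For every $T$ there are finitely many lattices in $G$ such that each $\Gamma$ with $D\cdot\Nm\nn\leq T$ is conjugate under $\operatorname{O}(p,q)$ to a subgroup of one of them.
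\end{lem}

\begin{proof}
By Hermite's theorem there are finitely many pairs $(k,v_0)$. After scaling $Q$ by a totally positive element, $\fa$ lies in a fixed set of representatives of the narrow class group. By Lemma \ref{lem:lattice}(2), the discriminant ideal of $\Lambda$ then lies in a finite set. So there are finitely many isometry classes of $\Lambda$ \cite[103:4]{OM}, and $\Gamma\subseteq\SO(\Lambda)\cap G$.
\end{proof}

We will use the following observation twice:
\begin{equation}\label{planes}
\parbox{0.85\textwidth}{the orthogonal complement of any $i$ vectors in $\Lambda_\pp$ contains an orthogonal sum of $e_\pp-i$ hyperbolic planes.}
\end{equation}
To see this, project a vector to a sum of hyperbolic planes. The projection is a multiple of a primitive vector $u$. Together with an isotropic basis vector that pairs with it to a unit, $u$ spans a hyperbolic plane. By Witt cancellation and Hensel's lemma, the complement of this plane is again a sum of hyperbolic planes. Now use induction on $i$.

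\subsection{Density of frames}

Let $m$ be a totally positive element of $\fa$ of least norm. Then
\begin{equation}\label{chalk}
\Nm m\leq\sqrt D\cdot\Nm\fa ,
\end{equation}
which is a case of a theorem of Chalk \cite{Chalk}. Indeed, otherwise Minkowski's theorem gives $0\neq w\in\fa$ with $|w|_v<|m|_v$ at all real places. Then $m+w$ and $m-w$ are totally positive, and the product of their norms is less than $(\Nm m)^2$.

\begin{defi}
A \textbf{frame} of length $s$ is a tuple $f=(v_1,\dots,v_s)$ of pairwise orthogonal vectors in $\Lambda$ with $Q(v_i)=m$, such that for each $\pp$ the linear forms $\langle\,\cdot\,,v_i\rangle/\alpha_\pp$ are linearly independent on $\Lambda/\pp\Lambda$.
\end{defi}

The group $\Gamma$ permutes the frames. If $f$ has length $s\leq r$, its stabilizer in $G$ is conjugate to $G_s$. Its stabilizer $\Gamma_f$ in $\Gamma$ is thus a lattice in $G_s$, defined over $k$ by the space $f^\perp$. These lattices describe the suborbifolds mentioned in the introduction.

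\begin{lem}\label{lem:density}
For $1\leq s\leq r$, we have
\[
\delta_s:=\frac1{\Vol(\Gamma)}\sum_f\Vol(\Gamma_f)\leq C\,D^{-3/40}(\Nm\nn)^{-1/6},
\]
where $f$ runs over the $\Gamma$-orbits of frames of length $s$.
\end{lem}

\begin{proof}
Let $\mathbf F$ be the $k$-variety of orthogonal $s$-tuples with $Q(v_i)=m$. Its dimension is $\sum_{i=0}^{s-1}(n-i-1)$. Fix a compact set $B_0$ with non-empty interior in the space $G/G_s$ of orthogonal $s$-tuples in $\R^{p,q}$ with $Q(v_i)=1$. Put $B:=\sqrt{m_{v_0}}\,B_0\subset\mathbf F(k_{v_0})$. By unfolding, $\delta_s$ is a fixed multiple of the mean, over $g\in\Gamma\bs G$, of the number of frames in $gB$. This mean does not change if we replace $\Gamma$ by a commensurable lattice that preserves the frames. We take the image of the stabilizer of $\Lambda$ in $\Spin(V)(k)$.

Now we apply Siegel's mass formula in Weil's form \cite{Weil}. The group $\Spin(V)$ has strong approximation with respect to $v_0$. Both it and the stabilizer of a point of $\mathbf F(k)$ have Tamagawa number one. Its $k$-points act transitively on $\mathbf F(k)$, by Witt's theorem and because $V$ and $f^\perp$ have the same spinor norms \cite[101:8]{OM}. Hence the mean is at most
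\begin{equation}\label{siegel}
D^{-\dim\mathbf F/2}\prod_v|\omega|_v(U_v),
\qquad
\omega=\frac{dv_1\cdots dv_s}{\prod_i dQ(v_i)\prod_{i<j}d\langle v_i,v_j\rangle}.
\end{equation}
Here $U_{v_0}=B$, and $U_v=\mathbf F(k_v)$ at the other real places. The set $U_\pp$ consists of the tuples in $\Lambda_\pp$ that satisfy the independence condition. By the product formula, we may normalize the measure on each $V_v$ by the factor $|\det\langle\,,\rangle|_v^{1/2}$.

We bound each local volume by a product of $s$ factors, indexed by $i=0,\dots,s-1$. The $i$-th factor accounts for the choice of $v_{i+1}$. At $v_0$ it is $C m_{v_0}^{n/2-i-1}$, by homogeneity. At another real place, $v_{i+1}$ lies on a sphere, and the factor is
\[
2^{-i/2}\,\kappa_{n-i}\,m_v^{n/2-i-1},\qquad \kappa_N:=\frac{(2\pi)^{N/2}}{(N/2-1)!},
\]
with the factorial defined by the gamma function.

At a prime $\pp$, replacing $Q$ by $Q_\pp$ produces the factor $|\alpha_\pp|_\pp^{n/2-i-1}$. After this, $\Lambda_\pp$ has volume $[\Lambda_\pp^\#:\Lambda_\pp]^{-1/2}\leq\ell^{-\nu_\pp/2}$. By the independence condition, the equations of $\mathbf F$ are smooth modulo $\pp$ along $U_\pp$, so it is enough to count solutions modulo $\pp$. The vector $v_{i+1}$ lies in a space of dimension $n-i$, which by \eqref{planes} splits off $e:=e_\pp-i$ hyperbolic planes. On a sum of $e$ hyperbolic planes, each value is taken at most $\ell^{2e-1}+\ell^e$ times. So there are at most $\ell^{n-i-1}(1+\ell^{1-e})$ choices, and the $i$-th factor is at most
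\[
|\alpha_\pp|_\pp^{n/2-i-1}\cdot\ell^{-\nu_\pp/2}(1+\ell^{1-e}).
\]
We always have $e\geq r\geq2$, and $e\geq3r-1\geq5$ if $\nu_\pp\leq1$. Therefore $\ell^{-\nu_\pp/2}(1+\ell^{1-e})$ is at most $1+\ell^{-4}$ if $\nu_\pp=0$, and at most $\ell^{-\nu_\pp/6}$ otherwise.

Since $\zeta_k(4)\leq\zeta(4)^d$, the total contribution of the index $i$ to \eqref{siegel} is at most
\[
C\,D^{-(n-i-1)/2}\Big(\frac{\Nm m}{\Nm\fa}\Big)^{n/2-i-1}\big(\zeta(4)\kappa_{n-i}\big)^d(\Nm\nn)^{-1/6}.
\]
We have $n-i\geq14$, and $\zeta(4)\kappa_N\leq7^{N/4}$ for all $N\geq14$: at $N=14$ the two sides are about $581$ and $907$, and their ratio decreases with $N$. By \eqref{chalk} and \eqref{mink}, the contribution is thus at most
\[
C\,(7^d/D)^{n/4}(\Nm\nn)^{-1/6}\leq C\,D^{-3/40}(\Nm\nn)^{-1/6}.
\]
Multiplying over $i$ proves the lemma.
\end{proof}

\subsection{The complex of frames}

We need a relative version of the complex in order to run an induction. Let $\T$ be a finite non-empty set of frames, the empty frame being allowed. Let $\Omega_\T$ be the set of frames $f$ such that the concatenation $(f,g)$ is a frame for every $g\in\T$. Let $C_*(\T)$ be the augmented chain complex that has the elements of $\Omega_\T$ of length $a+1$ as a basis in degree $a\geq-1$, with the usual boundary.

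Let $t$ be the set of vectors that occur in $\T$. Put $w(\T):=|t|$, and let $q(\T)$ be the negative index of $t^\perp$ at $v_0$.

\begin{lem}\label{lem:nonempty}
If $w(\T)\leq2r-2$ and $q(\T)\geq1$, then $\Omega_\T$ contains a frame of length one.
\end{lem}

\begin{proof}
It suffices to find $u\in t^\perp\cap\Lambda$ with $Q(u)=m$ such that, for each $\pp$, the reduction of $\langle\,\cdot\,,u\rangle/\alpha_\pp$ is not in the span of the forms given by $t$.

Such a vector exists locally. By \eqref{planes}, $t^\perp\cap\Lambda_\pp$ contains a hyperbolic plane, with isotropic basis $x,y$. Take $u_\pp:=x+(m/\alpha_\pp)y$. The form of $u_\pp$ takes a unit value on $y$, while those of $t$ vanish on $y$. The condition on $u_\pp$ is open. It is automatic when $2m/\alpha_\pp$ is a unit, as one sees by evaluating at $u_\pp$ itself.

Write $t^\perp$ as the sum of its radical and a non-degenerate space $W$. At $v_0$, the space $W$ has positive index at least $p-|t|\geq4$ and negative index at least $1$. It is positive definite at the other real places. By the Hasse--Minkowski theorem, $W$ represents $m$. By \cite[104:3]{OM}, the quadric $Q=m$ in $W$ has strong approximation with respect to $v_0$. So does its product with the radical, and this yields $u$.
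\end{proof}

\begin{lem}\label{lem:acyclic}
Let $j\geq-1$, and suppose $w(\T)\leq2r-2j-4$ and $q(\T)\geq j+2$. Then every cycle $z$ of degree at most $j$ in $C_*(\T)$ bounds a chain of norm at most $C|z|$.
\end{lem}

\begin{proof}
We use induction on $j$. Cycles of degree $-1$ are handled by Lemma \ref{lem:nonempty}. So let $z$ have degree $b$ with $0\leq b\leq j$.

For $a,a'\geq-1$, let $A_{a,a'}$ be the free abelian group on the following pairs $(\sigma,f)$. The frame $f\in\Omega_\T$ has length $a'+1$, and $\sigma=(u_0,\dots,u_a)$ is any tuple of vectors such that $(u_i,f)\in\Omega_\T$ for each $i$. Deleting entries of $\sigma$ and of $f$ gives two commuting differentials $\partial'$ and $\partial''$. We have $A_{-1,*}=C_*(\T)$.

First fix $f$, of length at most $j+1$. Appending $f$ to the members of $\T$ leaves $q(\T)$ unchanged and keeps $w(\T)\leq2r-2$. By Lemma \ref{lem:nonempty}, there is $u$ with $(u,f)\in\Omega_\T$. Inserting $u$ in front of $\sigma$ is a contraction for $\partial'$, of norm one.

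Next fix $\sigma$, with $1\leq a\leq j+1$. The corresponding $\partial''$-complex is $C_*(\T')$, where $\T'=\{(u_i,g):g\in\T,\ 0\leq i\leq a\}$. Here $w(\T')\leq w(\T)+a+1\leq w(\T)+2a$. Moreover $q(\T')\geq q(\T)-a$: passing to the complement of the positive vector $u_0\in t^\perp$ keeps the negative index, and each further vector lowers it by at most one. So the induction hypothesis applies to $\T'$, with $j-a$ in place of $j$.

By the first observation, we can choose $z_a\in A_{a,b-a}$ for $0\leq a\leq b+1$ with $\partial'z_0=z$ and $\partial'z_a=\partial''z_{a-1}$. Put $y_{b+2}:=0$. For $a=b+1,\dots,1$ in turn, $z_a-\partial'y_{a+1}$ is a $\partial''$-cycle. By the second observation, it equals $\partial''y_a$ for some $y_a$. All these chains can be chosen of norm at most $C|z|$.

Finally, $z_0-\partial'y_1$ is a $\partial''$-cycle, which $\partial'$ maps to $z$. Thus $z=\sum_uc_u$ with $\sum_u|c_u|\leq C|z|$, where $c_u$ is a cycle made of frames $f$ with $(u,f)\in\Omega_\T$. Inserting $u$ in front of each frame of $c_u$ gives the required chain.
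\end{proof}

\section{Efficient simplicial models}\label{sec:model}

We construct two models. The first uses ordinary balls. Its size is linear in the volume, up to a power of $d$, and it will be applied to the groups $\Gamma_f$. The second uses stretched balls and applies to the subgroups of a fixed lattice.

\subsection{Defining the flow}

For $x=g\cdot o\in X_s$ and $\xi$ in the Lie algebra of $G_s$, put $|\xi|_x:=\|\operatorname{Ad}(g)^{-1}\xi\|$. Here $\|\cdot\|$ is the Euclidean norm given by the Cartan involution at the base point $o$. The next lemma is a version of the retraction in \cite{Gelander}; we include a proof because our lattices may have torsion.

\begin{lem}\label{lem:flow}
There is $\epsilon_0=\epsilon_0(p,q)>0$ such that, for every lattice $\Gamma<G_s$, the set
\[
X_+:=\{x\in X_s:|\log\gamma|_x\geq\epsilon_0\text{ for all unipotent }1\neq\gamma\in\Gamma\}
\]
is a $\Gamma$-equivariant deformation retract of $X_s$.
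\end{lem}

\begin{proof}
By the Zassenhaus lemma, for small $\epsilon_0$ the unipotent $\gamma\in\Gamma$ with $|\log\gamma|_x\leq3\epsilon_0$ generate a nilpotent group. Being generated by unipotents, this group is unipotent. So it lies in the unipotent radical of a minimal parabolic subgroup. Move $x$ at unit speed away from the barycenter of the corresponding chamber at infinity. The positive root spaces at $x$ are mutually orthogonal, and each is expanded at rate at least $c$. Hence $\log|\log\gamma|_x$ grows at rate at least $c$ for all these $\gamma$.

These are convex conditions on the direction of motion. Using a partition of unity and averaging over finite stabilizers, we obtain a smooth $\Gamma$-invariant vector field of length at most one, along which $\log|\log\gamma|_x$ grows at rate at least $c/2$ whenever $|\log\gamma|_x\leq2\epsilon_0$. Every point flows into $X_+$ after a finite time, which depends continuously on the point. Stopping there gives the retraction.
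\end{proof}

\subsection{Ordinary balls}

\begin{lem}\label{lem:linear}
If $\Gamma<G_s$ is defined over $k$, then $\tau(\Gamma)\leq C\,D^{1/40}\Vol(\Gamma)$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the Stiefel manifold of orthonormal $(p-s)$-tuples in $\R^{p-s+r+1}$. It is compact and $r$-connected, and $\SO(p-s)$ acts freely on it. Put $\widetilde X:=(G_s\times\Sigma)/\SO(p-s)$, with a fixed metric invariant under the transitive action of $G_s\times\SO(p-s+r+1)$. The group $\Gamma$ acts freely on $\widetilde X$, so $M:=\Gamma\bs\widetilde X$ is a manifold, of volume $C\Vol(\Gamma)$. As $\widetilde X\to\widehat X_s$ has fiber $\Sigma$, we have $H_b(M;\Z)\cong H_b(Y(\Gamma);\Z)$ for $b<r$. Let $M_+\subseteq M$ be the part lying over $X_+$. By Lemma \ref{lem:flow}, its inclusion is an isomorphism on homology.

We claim that the injectivity radius of $M$ is at least $cd^{-2}$ on $M_+$. Suppose $\gamma\in\Gamma$ moves a point $[g,\sigma]$ lying over $X_+$ by at most $\eta$, where $\eta$ is small. Since $\SO(p-s)$ acts freely on $\Sigma$, the element $g^{-1}\gamma g$ is within $C\eta$ of the identity. So each eigenvalue $\lambda$ of $\gamma$ at $v_0$ satisfies $|\lambda-1|\leq C\eta$. It is an algebraic integer of degree at most $nd$, whose conjugates over the other real places lie on the unit circle. Thus its Mahler measure is at most $(1+C\eta)^n$.

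A non-zero algebraic integer of degree $N$ that is not a root of unity has Mahler measure at least $1+1/(52N\log6N)$ \cite{BM}. A root of unity of degree $N$ has order at most $2N^2$. So for $\eta\leq cd^{-2}$, all eigenvalues of $\gamma$ equal $1$. Then $\gamma$ is unipotent with $|\log\gamma|_{g\cdot o}<\epsilon_0$, hence trivial. This proves the claim.

Choose a maximal $\rho$-discrete subset of $M_+$, where $\rho$ is a small fixed multiple of $d^{-2}$. The open $\rho$-balls around its points are convex, and they form a good cover of an open set $U\supseteq M_+$. By volume comparison, the nerve has degree at most $C$ and at most $Cd^{2\dim M}\Vol(\Gamma)$ vertices. The inclusions $M_+\subseteq U\subseteq M$ show that $H_b(M;\Z)$ is a direct summand of $H_b(U;\Z)$, which is the homology of the nerve. Lemmas \ref{lem:gabber} and \ref{lem:finite} now give $\tau(\Gamma)\leq Cd^{2\dim M}\Vol(\Gamma)$, and \eqref{mink} finishes the proof.
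\end{proof}

\subsection{Stretched balls}

For the rest of this section, fix a lattice $\Gamma<G$, defined over $k$ by $V$. We first have to find directions in which to stretch. A uniform lattice has no cusps to provide them, so we enlarge the field.

Let $L/k$ be a quadratic extension in which $v_0$ splits and all other real places become complex. Denote its automorphism by a bar. The Witt index of $V_L$ is $q$ at the real places of $L$, and at least $(n-3)/2$ at all others. By the Hasse--Minkowski theorem, $\SO(V)$ has $L$-rank at least $r$. So, by the Solomon--Tits theorem, the poset $\mathcal P$ of proper parabolic $L$-subgroups of $\SO(V)$ is $(r-2)$-connected.

The group $\Gamma$ acts on $\mathcal P$ by conjugation. The group $H_P:=P\cap\bar P$ is connected and defined over $k$, and the stabilizer of $P$ is $\Gamma\cap P=\Gamma\cap H_P$. Let $N_P$ be the intersection of $\Gamma$ with the solvable radical of $H_P$. It is a normal subgroup of $\Gamma\cap P$, and $N_{\gamma P\gamma^{-1}}=\gamma N_P\gamma^{-1}$.

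\begin{lem}\label{lem:directions}
Each $N_P$ contains an element of infinite order.
\end{lem}

\begin{proof}
If the unipotent radical of $H_P$ is non-trivial, it has a non-trivial $k$-point, and a power of this point lies in $\Gamma$.

Otherwise, $R_u(P)\cap\bar P$ and $P\cap R_u(\bar P)$ are trivial, being normal unipotent subgroups of $H_P$. Take a maximal torus in $P\cap\bar P$. The roots of $R_u(\bar P)$ are then exactly the negatives of those of $R_u(P)$. So $P$ and $\bar P$ are opposite, with common Levi subgroup $H_P$. Hence $P$ is the parabolic subgroup attached to an $L$-cocharacter $\lambda$ of the center of $H_P$. Since $\bar P\neq P$, the cocharacter $\mu:=\lambda-\bar\lambda$ is non-trivial.

As $\bar\mu=-\mu$, it defines a $k$-morphism with finite kernel from the norm one torus of $L/k$ to the connected center of $H_P$. The unit groups of $L$ and $k$ have ranks $d$ and $d-1$. So there is a unit $u$ of relative norm one and infinite order. A power of $\mu(u)$ lies in $\Gamma$, hence in $N_P$.
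\end{proof}

Choose an $(r-1)$-connected simplicial complex $E$ of dimension at most $r$ on which $\Gamma$ acts freely and cocompactly. By the connectivity of $\mathcal P$, there is an equivariant map from the $(r-1)$-skeleton of $E$ to $\mathcal P$. By simplicial approximation, we may take it to be simplicial on an iterated barycentric subdivision $K_0$ of this skeleton. Let $K$ be the barycentric subdivision of $K_0$. The vertices of a simplex of $K$ lie in distinct $\Gamma$-orbits.

A vertex $x$ of $K$ is a simplex of $K_0$, so it is mapped to a chain $P_0\subset\dots\subset P_i$ in $\mathcal P$. Put
\[
A_x:=N_{P_0}\cdots N_{P_i}.
\]
Each factor normalizes the later ones, so $A_x$ is a solvable group. We have $A_{\gamma x}=\gamma A_x\gamma^{-1}$, and the groups attached to the vertices of a simplex $\sigma$ of $K$ are nested. By Lemma \ref{lem:directions}, they have a common element $z_\sigma$ of infinite order. As the action is free, we can arrange $z_{\gamma\sigma}=\gamma z_\sigma\gamma^{-1}$.

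Let $\epsilon>0$. Since $A_x$ is amenable and $x$ lies in finitely many simplices, there is a finite non-empty set $\Phi_x\subset A_x$ with $|z_\sigma\Phi_x\mathbin\triangle\Phi_x|\leq\epsilon|\Phi_x|$ for all $\sigma\ni x$. Again we arrange $\Phi_{\gamma x}=\gamma\Phi_x\gamma^{-1}$.

\begin{defi}
The \textbf{stretched ball} at $x$ is the finite set of vertices $S(x):=\Phi_x\cdot x$.
\end{defi}

Thus $S(\gamma x)=\gamma S(x)$, and $S(z_\sigma x)$ nearly coincides with $S(x)$ for $x\in\sigma$.

\subsection{Nerve construction}

\begin{thm}\label{thm:nerve}
There is $\beta=\beta(\Gamma)\geq1$ with the following property. For each $\eta>0$, all but finitely many subgroups $\Gamma'<\Gamma$ of finite index admit a CW complex $S$ such that:
\begin{enumerate}
\item $S$ has at most $\eta[\Gamma:\Gamma']$ cells of dimension less than $r$;
\item the cellular boundary of each cell has norm at most $\beta$;
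\item for $j<r$, the group $H_j(\Gamma')$ is a direct summand of $H_j(S)$, with any constant coefficients.
\end{enumerate}
\end{thm}

\begin{proof}
Order the vertices of $\Gamma'\bs K$ uniformly at random. Let $\phi(x)$ be the point of $S(x)$ whose image comes first. Ties are broken by fixed orders on the sets $S(x)$, chosen $\Gamma$-equivariantly. The map $\phi$ is $\Gamma'$-equivariant and finite-to-one, and it preserves $\Gamma$-orbits.

Cover $K$ by the sets $U_y$, where $U_y$ is the union of the open stars of the vertices in $\phi^{-1}(y)$. The nerve $\mathcal N$ of this cover has the sets $\phi(\sigma)$ as its simplices, and $\phi\colon K\to\mathcal N$ is simplicial. The vertices of a simplex of $\mathcal N$ lie in distinct $\Gamma$-orbits, so $\Gamma'$ acts freely on $\mathcal N$.

Call a simplex $\sigma$ of $K$ \emph{final} if $\phi(z_\sigma\sigma)\neq\phi(\sigma)$. The sequence $\phi(z_\sigma^i\sigma)$, $i\geq0$, is not constant, because $z_\sigma$ has infinite order and $\phi$ is finite-to-one. Also $z_{z_\sigma\sigma}=z_\sigma$. Hence every simplex of $\mathcal N$ is the image of a final simplex.

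Call $\sigma$ \emph{good} if $S(x)\cup S(z_\sigma x)$ injects into $\Gamma'\bs K$ for all $x\in\sigma$. For $\sigma=\gamma\sigma_0$ with $\sigma_0$ in a fixed set of orbit representatives, this fails only if $\Gamma'\gamma$ is fixed by one of finitely many non-trivial elements. By Theorem \ref{thm:farber}, for all but finitely many $\Gamma'$, the proportion of $\Gamma'$-orbits of simplices that are not good is at most $\epsilon$.

If $\sigma$ is good and $x\in\sigma$, then $\phi(x)\neq\phi(z_\sigma x)$ happens exactly when the first point of $S(x)\cup S(z_\sigma x)$ lies in the symmetric difference. This has probability at most $\epsilon$. So a good simplex is final with probability at most $r\epsilon$. Let $N_0$ be the number of $\Gamma$-orbits of simplices of $K$. For some order, $\Gamma'\bs\mathcal N$ then has at most $(r+1)\epsilon N_0[\Gamma:\Gamma']$ cells. We choose $\epsilon$ so that $(r+1)\epsilon N_0\leq\eta$.

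The space $E$ arises from $K$ by attaching $r$-cells. Attach the same cells to $\mathcal N$ by means of $\phi$, call the result $\mathcal N^+$, and put $S:=\Gamma'\bs\mathcal N^+$. Then (1) holds. Since $\phi$ is simplicial, (2) holds with a constant $\beta$ that depends only on $E$ and $K$. Finally, $\Gamma'$ acts freely on $\mathcal N^+$, so there are equivariant maps $E\to\mathcal N^+\to E\Gamma$. As $E$ is $(r-1)$-connected, the composite $\Gamma'\bs E\to S\to B\Gamma'$ is an isomorphism on $H_j$ for $j<r$. This gives (3).
\end{proof}

\section{Applications}\label{sec:appl}

We begin with the lattices of large discriminant or level.

\begin{thm}\label{thm:explicit}
Let $\Gamma<G$ be a lattice of level $\nn$, defined over a field of discriminant $D$. Then
\[
\dim_\K H_j(\Gamma;\K)+\log|\tors H_j(\Gamma;\Z)|\leq C\cdot\frac{\Vol(\Gamma)}{(D\cdot\Nm\nn)^{1/20}}
\]
for all fields $\K$ and all $j<r$.
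\end{thm}

\begin{proof}
Let $C_*$ be the complex of all frames, that is, $C_*(\T)$ with $\T$ consisting of the empty frame. By Lemma \ref{lem:acyclic} with $j=r-2$, its cycles of degree at most $r-2$ have fillings of proportional norm.

For $-1\leq a\leq r-2$, define homomorphisms $\psi\colon C_a\to C_{a+1}$ inductively, by letting $\psi(f)$ be such a filling of the cycle $f-\psi\partial f$. They have norm at most $C$; they need not be equivariant. Every cycle of degree $r-1$ is an integral combination of the cycles $f-\psi\partial f$, where $f$ is a frame of length $r$. These cycles have norm at most $C$.

Put $C'_a:=C_a$ for $0\leq a<r$. Let $C'_r$ be the free $\Z\Gamma$-module with one generator for each of these cycles, mapping to that cycle. Then
\[
C'_r\to C'_{r-1}\to\dots\to C'_0\to\Z\to0
\]
is exact. So in degrees below $r$, the homology of $\Gamma$ with coefficients in the tensor product of $C'_*$ and the singular chains of $\widehat X_0$ is $H_*(Y(\Gamma);\Z)$.

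Filtering by the degree in $C'_*$ gives a spectral sequence. If $f$ is a frame of length $s$, the inclusion $\widehat X_s\subset\widehat X_0$ that it determines is a $\Gamma_f$-equivariant map and a homotopy equivalence. By Shapiro's lemma, for $a<r$,
\[
E^1_{a,b}=\bigoplus_fH_b(Y(\Gamma_f);\Z),
\]
where $f$ runs over the $\Gamma$-orbits of frames of length $a+1$. There are finitely many such orbits, by Lemmas \ref{lem:density} and \ref{lem:linear}. For $1\leq b<r$, these groups are finite by Lemma \ref{lem:finite}.

The row $b=0$ is the complex of coinvariants of $C'_*$. Its basis elements have boundaries of norm at most $C$. By Lemma \ref{lem:gabber}, $\log|\tors E^2_{j,0}|$ is at most $C$ times the number of orbits of frames of length $j+1$, for all $j<r$.

Let $1\leq j<r$. The group $H_j(Y(\Gamma);\Z)$ is finite, so $E^\infty_{j,0}$ lies in $\tors E^2_{j,0}$. The other terms of total degree $j$ are subquotients of the finite groups $E^1_{j-b,b}$. We conclude that
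\[
\tau(\Gamma)\leq C\sum_f\tau(\Gamma_f),
\]
where $f$ runs over the (non-empty) set of orbits of frames of length $1,\dots,r$. Lemmas \ref{lem:linear} and \ref{lem:density} now give
\[
\tau(\Gamma)\leq C\,D^{1/40}\sum_{s=1}^r\delta_s\Vol(\Gamma)\leq C\,D^{-1/20}(\Nm\nn)^{-1/6}\Vol(\Gamma).
\]
The theorem follows from Lemma \ref{lem:tau}.
\end{proof}

Together with the second model, this covers all lattices.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is $V_0=V_0(p,q,\epsilon)$ such that each lattice $\Gamma<G$ with $\Vol(\Gamma)\geq V_0$ satisfies
\[
\dim_\K H_j(\Gamma;\K)+\log|\tors H_j(\Gamma;\Z)|\leq\epsilon\cdot\Vol(\Gamma)
\]
for all fields $\K$ and all $j<r$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:explicit}, there is $T$ such that the inequality holds whenever $D\cdot\Nm\nn>T$. By Lemma \ref{lem:finitelymany}, each remaining lattice is, up to a volume preserving automorphism of $G$, a subgroup of one of finitely many lattices $\Gamma_1,\dots,\Gamma_N$.

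Apply Theorem \ref{thm:nerve} to $\Gamma_i$, with $\eta$ so small that $\eta(1+\log\beta(\Gamma_i))\leq\epsilon\Vol(\Gamma_i)$. By Lemma \ref{lem:gabber}, the inequality then holds for all but finitely many subgroups of finite index in $\Gamma_i$. Choose $V_0$ larger than the covolumes of the finitely many exceptions.
\end{proof}

The condition $p\geq7q-1$ has a local origin. The lattice $\Lambda_\pp$ may contain only about $n/4$ hyperbolic planes, and each degree in Lemma \ref{lem:acyclic} uses up two of them. The parity of $p+q$ ensures that every lattice comes from a quadratic form. The conjecture remains open for the groups excluded by these conditions. We also obtain no rate of convergence in Theorem \ref{thm:main}, since Theorem \ref{thm:farber} provides none.

\end{document}
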